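\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\C{\mathbb{C}}
\def\disk{\mathbb{D}}
\def\Cc{\widehat{\C}}
\def\ol{\overline}
\def\eps{\varepsilon}
\def\phi{\varphi}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\modu}{mod}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Puzzles and Rigidity for Rational Maps]{Yoccoz Puzzles and Rigidity for Continuum-Wise Expansive Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that continuum-wise expansive rational maps are quasiconformally rigid, that they carry no invariant line fields unless they are flexible Latt\`es maps, and that they are limits of hyperbolic maps. The hypothesis is purely topological. It allows persistently recurrent critical points, and the Julia set may be the whole sphere.

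The main tool is a construction of Yoccoz puzzles that needs no rays and no invariant graph. The puzzles survive perturbation. On an open set of rational maps that contains all postcritically finite ones, this reduces the conjecture on invariant line fields to polynomials.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The expected picture of the space $\Rat_d$ of rational maps of degree $d\geq 2$ rests on three conjectures. Hyperbolic maps should be dense; no Julia set should carry an invariant line field, except that of a flexible Latt\`es map; and with the same exception, a map should be determined by its topological dynamics together with its conformal dynamics on the Fatou set.

When critical points are strongly recurrent, the main tool for these questions is the Yoccoz puzzle. Puzzles have usually been cut out by an invariant graph that comes from a special feature of the map: external rays for a polynomial, or chains of root basins for a Newton map. A general rational map has no such feature, and may have no Fatou set at all. In this paper, we construct puzzles from a topological expansion property alone.

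\begin{definition}[Continuum-Wise Expansive]
\label{Def_Expansive}
A {\em continuum} is a compact connected set with more than one point. It is {\em $r$-stable} for a rational map $f$ if it and all its forward images have spherical diameter at most $r$. We call $f$ {\em continuum-wise expansive}, or {\em cw-expansive}, if for some $r>0$, no $r$-stable continuum meets the Julia set $J(f)$.
\end{definition}

The term is due to Kato \cite{Kato}. An equivalent condition is that the iterated preimages of small disks centered on $J(f)$ shrink uniformly to points (see Section \ref{Sec_Puzzle}). No rate is required, and no bound on the degrees. The condition is invariant under topological conjugacy. It holds for postcritically finite maps, for topological Collet--Eckmann maps \cite{PRS}, and for maps with a Cantor Julia set and an attracting fixed point. By Yoccoz's theorem \cite{Hubbard}, it also holds for maps as recurrent as the quadratic Fibonacci polynomial. Our first two results establish all three conjectures for this class.

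\begin{theorem}[Rigidity]
\label{Thm_Rigidity}
Let $f$ be a cw-expansive rational map, and let $h$ be an orientation-preserving homeomorphism of $\Cc$ that conjugates $f$ to a rational map. If $h$ is quasiconformal on the Fatou set, then it is quasiconformal on $\Cc$.

If $f$ is not a flexible Latt\`es map, then $J(f)$ carries no invariant line field. In this case, if $h$ is conformal on the Fatou set (for instance if $J(f)=\Cc$), then $h$ is a M\"obius transformation.
\end{theorem}

\begin{theorem}[Hyperbolic Approximation]
\label{Thm_Approximation}
Every cw-expansive map in $\Rat_d$ is a limit of hyperbolic maps in $\Rat_d$.
\end{theorem}

The third result describes all maps near a cw-expansive one, with no assumption on their dynamics. Whatever escapes the first two theorems comes from embedded polynomials.

\begin{theorem}[Reduction to Polynomials]
\label{Thm_Reduction}
The set of cw-expansive maps has an open neighborhood $\mathcal P\subset\Rat_d$ with the following property. Every $g\in\mathcal P$ has $s\leq 2d-2$ polynomial-like restrictions of iterates, with connected filled Julia sets $Y_1,\dots,Y_s$, such that:
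\begin{enumerate}
\item $g$ is cw-expansive if and only if the straightenings of these restrictions are; in particular, it is cw-expansive if $s=0$;
\item unless $g$ is a flexible Latt\`es map, every invariant line field on $J(g)$ is supported on the iterated preimages of $Y_1,\dots,Y_s$.
\end{enumerate}
Consequently, if no connected polynomial Julia set carries an invariant line field, then hyperbolic maps are dense in $\mathcal P$.
\end{theorem}

For example, every postcritically finite map has a neighborhood in which {\em all} non-renormalizable maps satisfy Theorems \ref{Thm_Rigidity} and \ref{Thm_Approximation}. We do not prove density of hyperbolicity itself: the polynomial conjecture in Theorem \ref{Thm_Reduction} remains a hypothesis, and we say nothing about maps outside $\mathcal P$.

Results of this kind were known for special families. For finitely renormalizable polynomials without indifferent cycles they are due to Yoccoz \cite{Hubbard}, to Avila, Kahn, Lyubich and Shen \cite{AKLS}, and to Kozlovski and van Strien \cite{KvS}. Yin and Zhai treated Cantor Julia sets \cite{YZ,Zhai}. Roesch constructed puzzles for cubic Newton maps \cite{Roesch}, and R\"uckert \cite{Rueckert} proposed his Newton graphs as a way to higher degrees. This was carried out in \cite{DLSS,DS,RYZ}, and Drach and Schleicher \cite{DS} suggested that the alternative ``rigid or polynomial'' should be a general principle for rational maps. Theorem \ref{Thm_Reduction} is a version of this principle on $\mathcal P$.

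For general rational maps, the earlier rigidity theorems that we know require pullbacks of bounded degree or quantitative control of the critical orbits; see \cite{Haissinsky,PR,GS,RL}. The closest to our construction are the nice sets of Rivera-Letelier and Przytycki \cite{RL,PRL}, obtained from backward contraction or exponential shrinking in the spherical metric, and the Markov partitions of Rees \cite{Rees}, which persist near geometrically finite maps. Our starting observation is that backward contraction is automatic if sizes are measured in a dynamical metric, in the spirit of \cite{HP}. We combine the resulting puzzles with the complex bounds for box mappings \cite{KSS,KL,KvS,CDKS}, which we quote as Theorem \ref{Thm_Bounds}.

\smallskip
Section \ref{Sec_Puzzle} constructs the puzzle, and Section \ref{Sec_Geometry} studies the shapes of its pieces. Theorems \ref{Thm_Rigidity} and \ref{Thm_Reduction} are proved in Section \ref{Sec_Rigidity}, and Theorem \ref{Thm_Approximation} in Section \ref{Sec_Approximation}.

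\subsection{Notation}
Distances and derivatives are spherical, and $B(x,s)$ is a round disk. A {\em pullback} of a domain $W$ under $g$ is a component of $g^{-n}(W)$ for some $n\geq0$. A domain $W$ is {\em $H$-round} if it contains a disk of radius $(\diam W)/H$. An {\em invariant line field} on $J(g)$ is an invariant Beltrami differential that has modulus $1$ on a subset of $J(g)$ of positive area and vanishes elsewhere.

We use the standard form of Koebe's theorem for maps of bounded degree; compare \cite{HP,PR}.

\begin{lemma}[Bounded Distortion]
\label{Lem_Koebe}
Let $\phi:U^+\to W^+$ be a proper holomorphic map of degree at most $D$ between simply connected domains, each of which omits a disk of radius $\delta$. Let $W\Subset W^+$ be a Jordan disk with $\modu(W^+\setminus\ol W)\geq\delta$, and let $U$ be a component of $\phi^{-1}(W)$.

For every $t>0$ there is $t'=t'(t,D,\delta)>0$ with the following property. Let $z\in U$, let $B\subset W$ be a disk centered at $\phi(z)$, and let $B'$ be the component of $\phi^{-1}(B)$ containing $z$. If $B$ has radius at least $t\diam W$, then $B'\supset B(z,t'\diam U)$. If $B$ has radius at most $t'\diam W$, then $B'\subset B(z,t\diam U)$. In particular, if $W$ is $H$-round, then $U$ is $H'(H,D,\delta)$-round.
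\qed
\end{lemma}

A point $x\in J(g)$ is {\em conical} if there are $s>0$ and $D$ such that for infinitely many $n$, the map $g^n$ has degree at most $D$ on the component of $g^{-n}(B(g^n(x),s))$ containing $x$.

\begin{proposition}[Conical Points]
\label{Prop_Conical}
{\em \cite{Haissinsky,MM}} If the support of an invariant line field contains a set of conical points of positive area, then the map is a flexible Latt\`es map.
\qed
\end{proposition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Puzzle}
\label{Sec_Puzzle}

Fix a cw-expansive map $f$ and a constant $r$ as in Definition \ref{Def_Expansive}. We may decrease $r$, and we assume that $g(B(x,r))\subset B(g(x),1)$ for all $x$ and all $g$ near $f$. Then the maximum principle applies to $g$ on disks of radius $r$.

\begin{lemma}[Only Attracting Basins]
\label{Lem_Fatou}
Every point in the Fatou set of $f$ converges to an attracting cycle.
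\end{lemma}
\begin{proof}
By Sullivan's theorem, it suffices to exclude parabolic basins and rotation domains. The closure of a small attracting petal is $r$-stable and meets $J(f)$.

In a rotation domain, consider invariant circles that tend to the boundary; we may assume that their diameters exceed $r$. The quantity $\sup_n\diam f^n(\alpha)$ depends continuously on the arc $\alpha$ in such a circle, so it equals $r$ for some $\alpha$. After replacing $\alpha$ by an iterate, we have $\diam\alpha\geq r/2$. A Hausdorff limit of these arcs is an $r$-stable continuum in $J(f)$.
\end{proof}

Take a union of small disks around the attracting periodic points that is mapped compactly into itself. Let $T$ be an iterated preimage of this union that contains all critical points in the Fatou set; it is empty if $J(f)=\Cc$. Then $\ol T\cap J(f)=\emptyset$. For $g$ near $f$, we have $g(\ol T)\subset T$, and all orbits in $T$ converge to attracting cycles. Let $X_g$ be the set of points whose $g$-orbits avoid $T$. Thus $J(g)\subset X_g$ and $X_f=J(f)$.

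\begin{theorem}[Puzzles Exist]
\label{Thm_Puzzle}
There are a neighborhood $\mathcal N\subset\Rat_d$ of $f$ and $\eta>0$ such that for every $g\in\mathcal N$, there is a finite union $V$ of Jordan disks with disjoint closures and with the following properties:
\begin{enumerate}
\item[(P1)] all critical points of $g$ lie in $V\cup T$, and $\dist(V,T)>\eta$;
\item[(P2)] $\dist(g^n(\partial V),V)>\eta$ for all $n\geq1$;
\item[(P3)] if a Jordan disk lies in the $\eta$-neighborhood of $V$, then all its pullbacks are Jordan disks of diameter at most $r/2$;
\item[(P4)] a point whose orbit avoids $V\cup T$ is a conical point of $J(g)$ and lies in no $\eta$-stable continuum.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We shrink the neighborhood of $f$ finitely many times. For $g$ in it, put
\[
d_n(x,y):=\max_{0\leq j\leq n}\dist(g^j(x),g^j(y))\;,
\]
and write $\diam_n$ for the diameter in this metric. A connected set $S$ has {\em order $n$} if $\diam_nS\leq r$ and $g^n(S)\not\subset T$. It then has every smaller order as well.

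\begin{lemma}[Coarse Expansion]
\label{Lem_Coarse}
For every $\eps>0$ there is $N$ such that for all $g$ near $f$ and all $n\geq0$, every set $S$ of order $n+N$ satisfies $\diam_nS\leq\eps$.
\end{lemma}
\begin{proof}
It suffices to treat $n=0$ and apply the result to the images of $S$. If this case fails, there are maps $g_k\to f$ and sets $S_k$ of order $k$ for $g_k$ with $\diam S_k>\eps$. A Hausdorff limit of their closures is an $r$-stable continuum for $f$ that meets $X_f=J(f)$.
\end{proof}

Fix $\eps\leq r/1000$ so small that for $g$ near $f$, the components of the preimage of any set of diameter at most $\eps$ have diameter at most $r$. Fix the corresponding $N$. By induction on $m$,
\begin{equation}
\label{Eqn_Order}
\begin{gathered}
\text{if a domain $S$ has order $n\geq N$,}\\
\text{then every component of $g^{-m}(S)$ has order $n+m$.}
\end{gathered}
\end{equation}
All these components have diameter at most $\eps$. If $S$ is a Jordan disk, the maximum principle shows, as for polynomials, that they are Jordan disks. For $g=f$, it follows from \eqref{Eqn_Order} and Lemma \ref{Lem_Coarse} that pullbacks of small disks centered on $J(f)$ stay small and shrink uniformly to points. Conversely, such shrinking clearly implies cw-expansivity.

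Let $c_1,\dots,c_b$ be the distinct critical points of $f$ in $J(f)$. None is periodic, so we can number them such that $f^m(c_i)=c_j$ with $m\geq1$ implies $i<j$. For a large integer $k$, put $k_i:=k+iN$. For $\rho\leq r/2$, let $U_i(\rho)$ be the component of
\[
\{z\,:\,d_{k_i}(z,c_i)<\rho\}
\]
that contains $c_i$, and let $U(\rho):=\bigcup_iU_i(\rho)$. These sets depend on $g$. Each $U_i(\rho)$ is simply connected by the maximum principle, and has order $k_i$ if $g$ is close enough to $f$.

By Lemma \ref{Lem_Coarse}, the sets $U_i(r/2)$ are as small as we wish if $k$ is large and $g$ is close to $f$. We fix $k$ and shrink the neighborhood of $f$ so that these sets have disjoint closures, stay at a definite distance from $T$, and satisfy
\begin{equation}
\label{Eqn_Return}
g^m(U_i(r/2))\cap U_j(r/2)\neq\emptyset,\quad 1\leq m\leq bN\quad\Longrightarrow\quad i<j\;.
\end{equation}

The next lemma is the key step. Its first half is backward contraction in the metrics $d_{k_i}$; its second half follows the construction of nice sets in \cite{RL}.

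\begin{lemma}[Chains of Pullbacks Are Short]
\label{Lem_Chains}
Let $E$ be a connected subset of $\bigcup_{m\geq1}g^{-m}(U(r/3))$. If $E$ meets $U_i(\rho)$ with $\rho\leq r/3$, then $E\subset U_i(\rho+\eps)$.
\end{lemma}
\begin{proof}
We first prove the conclusion for a component $W$ of $g^{-m}(U_j(r/2))$, $m\geq1$, that meets $U_i(\rho)$. By \eqref{Eqn_Return}, either $i<j$ or $m>bN$. In both cases $k_j+m\geq k_i+N$. Hence $W$ has order $k_i+N$ by \eqref{Eqn_Order}, so $\diam_{k_i}W\leq\eps$ and $W\subset U_i(\rho+\eps)$.

Now put $O_n:=\bigcup_{m=0}^ng^{-m}(U(r/3))$. We show by induction that for each $j$, the component of $O_n$ containing $c_j$ lies in $U_j(r/2)$. This is clear for $n=0$. Suppose that it holds for $n$, and let $W$ be a component of $g^{-1}(O_n)$. The images $g(W),g^2(W),\dots$ remain in $O_n$ up to and including the first one that meets $U(r/3)$. That image lies in some $U_j(r/2)$. So the first paragraph applies to a pullback containing $W$:
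\begin{equation}
\label{Eqn_Chain}
W\cap U_i(\rho)\neq\emptyset\quad\Longrightarrow\quad W\subset U_i(\rho+\eps)\;.
\end{equation}
We have $O_{n+1}=U(r/3)\cup g^{-1}(O_n)$. By \eqref{Eqn_Chain}, a component $W$ that meets $U_i(r/3)$ meets no other $U_j(r/3)$. Hence the component of $O_{n+1}$ containing $c_i$ lies in $U_i(r/3+\eps)$, which completes the induction.

Thus \eqref{Eqn_Chain} holds for all $n$. The lemma follows because $E$ lies in an increasing union of such sets $W$.
\end{proof}

Choose round disks $\Delta_i$ centered at $c_i$ such that $\Delta_i\subset U_i(r/50)$ for all $g$ near $f$, and put $\Delta:=\bigcup_i\Delta_i$. We may assume that the critical points of all these $g$ lie in a fixed compact subset of $\Delta\cup T$.

\begin{lemma}[Expansion Away From Critical Points]
\label{Lem_Expansion}
There are $c>0$ and $\lambda>1$ such that for all $g$ near $f$, we have $\|Dg^m(x)\|\geq c\lambda^m$ whenever $x,\dots,g^{m-1}(x)\notin\Delta\cup T$.
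\end{lemma}
\begin{proof}
Let $\Lambda\subset J(f)$ be the compact set of points whose $f$-orbits avoid $\Delta\cup T$. Pullbacks of sufficiently small disks along orbits in $\Lambda$ are too small to reach a critical point. So they are univalent, and they shrink uniformly. Hence $\|Df^M\|>3$ on $\Lambda$ for some $M$. By compactness there is $M'\geq M$ such that for $g$ near $f$, we have $\|Dg^M(x)\|>2$ whenever $x,\dots,g^{M'}(x)\notin\Delta\cup T$. The claim follows, because $\|Dg\|$ is bounded below outside $\Delta\cup T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Puzzle}]
Fix $g$. Choose Jordan disks $G_j$ with $U_j(r/4)\subset G_j\Subset U_j(r/3)$ whose boundaries are analytic and avoid the critical orbits of $g$. Put $G:=\bigcup_jG_j$. For each $m$, the components of $g^{-m}(G)$ are Jordan disks with analytic boundaries and disjoint closures.

Fix $i$. Let $\gamma_0$ be a parametrized analytic Jordan curve in $U_i(r/16)\setminus U_i(r/20)$ that surrounds $c_i$. For $m\geq1$, we obtain a closed curve $\gamma_m$ from $\gamma_{m-1}$ as follows: for each component $W$ of $g^{-m}(G)$, push the part of $\gamma_{m-1}$ inside $W$ out to $\partial W$. Then $g^m\circ\gamma_m$ avoids $G$.

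Let $0\leq l\leq m$. The points $\gamma_l(t)$ and $\gamma_m(t)$ are equal, or are joined by a chain of the closed disks $\ol W$ used in steps $l+1,\dots,m$. Lemma \ref{Lem_Chains} applies to the image of this chain under $g^l$, and gives
\begin{equation}
\label{Eqn_Curve}
\gamma_m\subset U_i(r/15)\setminus U_i(r/25)\;,\qquad
g^l(\gamma_m)\cap U(r/5)=\emptyset\quad(1\leq l\leq m)\;.
\end{equation}

Consider a disk $W$ that is used in step $m$. For $0\leq l<m$, the set $g^l(\ol W)$ contains a point outside $U(r/25)$ by \eqref{Eqn_Curve}. So it avoids $\Delta$, again by Lemma \ref{Lem_Chains}. It also avoids $T$. Therefore $g^m$ maps $W$ conformally onto some $G_j$, and $\diam W=O(\lambda^{-m})$ by Lemma \ref{Lem_Expansion}.

It follows that the $\gamma_m$ converge uniformly to a closed curve $\gamma$ that winds once around $\Delta_i$. A locally connected continuum that separates two points contains a Jordan curve that separates them \cite{Whyburn}. So $\gamma$ contains the boundary of a Jordan disk $V_i$ with $\Delta_i\subset V_i\subset U_i(r/14)$. By \eqref{Eqn_Curve}, all forward images of $\partial V_i$ avoid $U(r/5)$.

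Put $V:=\bigcup_iV_i$. For small $\eta$, independent of $g$, the $2\eta$-neighborhood of $V_i$ lies in $U_i(r/5)$. This gives (P1) and (P2), and (P3) follows from \eqref{Eqn_Order}. Along an orbit that avoids $V\cup T$, Lemma \ref{Lem_Expansion} shows that a fixed iterate of $g$ is univalent and expanding on disks of a fixed radius. After decreasing $\eta$, this gives (P4).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Geometry of Puzzle Pieces}
\label{Sec_Geometry}

Fix $g\in\mathcal N$ and $V$ as in Theorem \ref{Thm_Puzzle}. Also fix an orientation-preserving homeomorphism $h$ such that $h\circ g\circ h^{-1}$ is rational; it may be the identity. The arguments of this section adapt those of \cite{KSS,KvS,YZ} to our puzzle.

\subsection{Pieces and Fibers}
A {\em piece of time $m$} is a component $Q$ of $g^{-m}(V)$. Its {\em degree} $\deg Q$ is the degree of $g^m$ on $Q$, and its {\em depth} is the number of $l$ with $0\leq l<m$ and $g^l(Q)\subset V$. We call $Q$ {\em $H$-good} if both $Q$ and $h(Q)$ are $H$-round. By (P2), if two distinct pieces meet, then the one of larger time is compactly contained in the other.

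Let $K\subset X_g$ be the set of points that visit $V$ infinitely often. The {\em fiber} $Y(x)$ of $x\in K$ is the intersection of all pieces containing $x$. Fibers map onto fibers, and a piece that meets a fiber contains it. If $Y(x)=\{x\}$, then the iterates are not equicontinuous at $x$, so $x\in J(g)$.

Let $Y$ be a fiber of period $p$, let $Q\supset Y$ be a piece of large time, and let $Q'$ be the component of $g^{-p}(Q)$ containing $Y$. Then $Q'\Subset Q$, all critical points of $g^p:Q'\to Q$ lie in $Y$, and $Y$ is the non-escaping set of this map. If the cycle of $Y$ contains a critical point, this map is polynomial-like with connected filled Julia set $Y$ \cite{DH}. We denote by $R$ the set of points whose orbits land in such a critical cycle of fibers.

\begin{lemma}[Stable Continua Lie in Fibers]
\label{Lem_Stable}
An $\eta$-stable continuum $L$ that contains a point $x\in K$ is contained in $Y(x)$.
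\end{lemma}
\begin{proof}
Suppose $g^m(x)\in V$. Since $x$ visits $V$ again, (P2) shows that $g^m(L)$ avoids $\partial V$. Hence $g^m(L)\subset V$.
\end{proof}

\begin{lemma}[First Entry]
\label{Lem_Entry}
Let $Q$ be a piece, and let $n\geq1$ be minimal with $g^n(x)\in Q$. Then $g^n$ has degree at most $D_0:=d^{2d-1}$ on the component of $g^{-n}(Q)$ containing $x$.
\end{lemma}
\begin{proof}
Let $Q_l$ be the component of $g^{-(n-l)}(Q)$ containing $g^l(x)$. If $Q_l$ met $Q_{l'}$ with $1\leq l<l'\leq n$, then $Q_l\subset Q_{l'}$, and $x$ would enter $Q$ at time $n-l'+l$. So each critical point lies in at most one of $Q_1,\dots,Q_n$.
\end{proof}

We say that $x\in K$ has {\em bounded degree} if for some $D$, it lies in infinitely many pieces of degree at most $D$. Otherwise it has {\em unbounded degree}.

\begin{lemma}[Bounded Degree]
\label{Lem_Bounded}
If $x$ lies in infinitely many pieces of degree at most $D$, then $Y(x)=\{x\}$ and $x$ is conical. Moreover, $x$ lies in arbitrarily small $H$-good pieces, where $H$ depends on $D$ but not on $x$.
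\end{lemma}
\begin{proof}
Choose Jordan disks $V_j^+\Supset V_j$ in the $\eta$-neighborhoods of the components $V_j$ of $V$. Let $Q\ni x$ have time $m$ and degree at most $D$. Let $n>m$ be the time of the next visit of $x$ to $V$, say to $V_j$. Let $Q'\subset W$ be the pullbacks of $V_j\subset V_j^+$ under $g^n$ that contain $x$.

By (P2), $g^l(W)$ avoids $\partial V$ for $l<n$. Hence $W\subset Q$, and for $m<l<n$ the set $g^l(W)$ avoids $V\cup T$. So $g^n$ has degree at most $dD$ on $W$. This bounds $\modu(Q\setminus\ol{Q'})$ from below. We obtain infinitely many disjoint nested annuli of definite modulus, so $Y(x)=\{x\}$. By Lemma \ref{Lem_Koebe}, both $Q'$ and $h(Q')$ are uniformly round. The same degree bound holds with $B(g^n(x),\eta)$ in place of $V_j^+$, so $x$ is conical.
\end{proof}

\subsection{Complex Bounds}
For points of unbounded degree, we need the theory of box mappings. Let $\mathcal U\Subset\mathcal V$ each be a finite union of Jordan disks with disjoint closures. A {\em box mapping} is a holomorphic map $F:\mathcal U\to\mathcal V$ that maps each component of $\mathcal U$ properly onto a component of $\mathcal V$. Its pieces and fibers are defined as above. A {\em child} of a piece $P$ is a piece $P'$ that contains a critical point and is such that, for some $n\geq1$, $F^{n-1}$ maps $F(P')$ conformally onto $P$.

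The following theorem is due to Kozlovski and van Strien \cite{KvS}; see also \cite{CDKS} and \cite{YZ}. It rests on the enhanced nest of \cite{KSS} and the covering lemma of Kahn and Lyubich \cite{KL}. Its hypotheses say that $F$ is non-renormalizable and persistently recurrent.

\begin{theorem}[Complex Bounds]
\label{Thm_Bounds}
Let $F$ be a box mapping whose critical orbits stay in $\mathcal U$. Suppose that no critical fiber is periodic, that every critical orbit visits every piece containing a critical point infinitely often, and that every such piece has only finitely many children.

Then for each critical point $c$, there are $\delta>0$ and pieces $I_n\Subset I_n^+$ that contain $c$ and shrink to $c$, such that $I_n$ is $(1/\delta)$-round, $\modu(I_n^+\setminus\ol{I_n})\geq\delta$, and no critical orbit meets $I_n^+\setminus I_n$. These pieces are defined combinatorially, so they correspond under a topological conjugacy of box mappings.
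\qed
\end{theorem}

\begin{proposition}[Unbounded Degree]
\label{Prop_Unbounded}
There are $\delta>0$ and $H$ such that every $x\in K\setminus R$ of unbounded degree has the following properties.
\begin{enumerate}
\item $Y(x)=\{x\}$, the orbit of $x$ is not dense in $\Cc$, and $x$ lies in arbitrarily small $H$-good pieces.
\item Some iterate $y$ of $x$ lies in arbitrarily small pieces $Q\Subset Q^+$ and $P$ for which $\modu(Q^+\setminus\ol Q)\geq\delta$ and there is a proper map $\Phi:P\to Q^+$ of degree between $2$ and $D_0^2$. The map $\Phi$ is an iterate of $g$ followed by a univalent inverse branch of an iterate. The point $\Phi(y)$ and all critical values of $\Phi$ lie in $Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first observe that
\begin{equation}
\label{Eqn_Finite}
\text{the orbit of $g(x)$ visits only finitely many pieces of each degree.}
\end{equation}
Otherwise, the first entries into these pieces would show that $x$ has bounded degree, by Lemma \ref{Lem_Entry}.

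Call a piece {\em frequent} if the orbit of $x$ visits it infinitely often. Let $Q$ be frequent. By \eqref{Eqn_Finite} and Lemma \ref{Lem_Entry}, the orbit meets only finitely many domains of first return to $Q$. So its visits to $Q$ have bounded gaps, and some return domain $Q'\Subset Q$ is frequent. The visits to $Q'$ have bounded gaps as well. Hence every point of the limit set $\omega(x)$ visits $\ol{Q'}\subset Q$ with uniformly bounded gaps. In particular, $\omega(x)\subset K\neq\Cc$.

Let $\Omega$ be the union of the fibers that meet $\omega(x)$. This set is forward invariant. A piece meets $\Omega$ if and only if it is frequent, and then all points of $\Omega$ visit it with uniformly bounded gaps.

There is no periodic fiber in $\Omega$. If there were one, every piece meeting $\Omega$ would meet its cycle, so $\Omega$ would equal this cycle. The orbit of $x$ would converge to the cycle, and would land in it because a periodic fiber is a non-escaping set. Then $x$ would lie in $R$ or, if the cycle has no critical point, would have bounded degree.

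Let $C$ be the set of critical points in $\Omega$. Every other critical point lies in only finitely many pieces, or in a piece that is not frequent. So there are an iterate $y$ of $x$ and a number $m_0$ such that
\begin{equation}
\label{Eqn_OnlyC}
\begin{gathered}
\text{pieces of time at least $m_0$ that meet the orbit of $y$}\\
\text{contain no critical points outside $C$.}
\end{gathered}
\end{equation}
Since $x$ has unbounded degree, $C\neq\emptyset$. The frequent pieces are those visited by the orbits of $C$, so they depend only on $C$.

\medskip\noindent\textit{A box mapping.}
Let $\mathcal V$ be the union of the pieces of depth $j$ that meet $C$. Choose $j$ so large that these pieces have disjoint closures, that frequent pieces of depth at least $j$ contain no critical points outside $C$, and that no critical orbit meets $\partial\mathcal V$. The last condition can be met because an orbit meets $\partial V$ at most once. Points of $\partial\mathcal V$ lie in $V$ and visit $V$ exactly $j$ times, so they never return to $\ol{\mathcal V}$.

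It follows that the domains of first return to $\mathcal V$ have disjoint closures inside $\mathcal V$. Only finitely many of them meet $\Omega$. On these, the first return map is a box mapping $F$ with critical set $C$, and its pieces are pieces of $g$. The children of a given piece are frequent and have bounded degree, so there are finitely many by \eqref{Eqn_Finite}. Thus Theorem \ref{Thm_Bounds} applies to $F$ and to $h\circ F\circ h^{-1}$. We obtain pieces $I_n\Subset I_n^+$ around a point of $C$ such that both they and their images under $h$ satisfy its bounds. There are finitely many possible sets $C$, so the bounds can be taken independent of $x$.

\medskip\noindent\textit{Pulling back the bounds.}
For large $n$, let $Q\Subset Q^+$ be the pullbacks of $I_n\Subset I_n^+$ along the orbit of $y$ up to its first entry into $I_n$. By \eqref{Eqn_OnlyC}, the map $Q^+\to I_n^+$ has no critical values outside $I_n$. So it has the same degree as $Q\to I_n$, which is at most $D_0$. Hence the annuli $Q^+\setminus\ol Q$ have definite modulus. Since the time of $Q^+$ tends to infinity, $Y(y)$ is a point, and so is $Y(x)$.

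The orbit of $x$ meets each critical point at most once. So for large $n$, pulling $Q^+$ back from $y$ to $x$ costs a degree of at most $D_0$. Now Lemma \ref{Lem_Koebe} proves (1).

Among the forward images of the pair $(Q,Q^+)$, let $(L,L^+)$ be the first for which $L^+$ contains a critical point $c$; this happens at $(I_n,I_n^+)$ at the latest. Then $c\in L\cap C$, the map $Q^+\to L^+$ is conformal, and the orbits of $C$ avoid $L^+\setminus L$. Let $L'\ni c$ be the domain of first return to $L$. Follow $y$ to its first entry into $L'$, and then to $L$. Let $P\ni y$ be the pullback of $L^+$ along this orbit.

As before, $P\to L^+$ has all its critical values in $L$. Its degree is at most $D_0^2$, and at least $2$ because $c\in L'$. Composing it with the inverse of $Q^+\to L^+$ gives the map $\Phi$ in (2).
\end{proof}

Together with (P4), the results of this section give the following.
\begin{equation}
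\label{Eqn_Summary}
\begin{gathered}
\text{A point of $X_g\setminus R$ lies in no $\eta$-stable continuum.}\\
\text{It is conical, or it satisfies Proposition \ref{Prop_Unbounded}.}
\end{gathered}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems \ref{Thm_Rigidity} and \ref{Thm_Reduction}}
\label{Sec_Rigidity}

\begin{proof}[Proof of Theorem \ref{Thm_Reduction}]
Let $\mathcal P$ be the union of the interiors of the neighborhoods $\mathcal N$ of all cw-expansive maps. For $g\in\mathcal N$, choose one fiber $Y_i$ from each critical cycle of fibers.

By \eqref{Eqn_Summary} and Lemma \ref{Lem_Stable}, an $\eta$-stable continuum that meets $J(g)$ has an iterate in some $Y_i$, and this iterate meets $\partial Y_i$. Straightening is a topological conjugacy near the compact set $Y_i$. This proves (1).

For (2), we use an argument of Shen \cite{Shen}. Suppose that $g$ is not a flexible Latt\`es map, and that an invariant line field $\mu$ is non-zero on a subset of $J(g)\setminus R$ of positive area. By Proposition \ref{Prop_Conical} and \eqref{Eqn_Summary}, almost every point $x$ of this subset satisfies Proposition \ref{Prop_Unbounded}. We can choose $x$ so that $\mu$ is non-zero and approximately continuous at every iterate of $x$, in particular at $y$.

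Take maps $\Phi_n:P_n\to Q_n^+$ as in that proposition, with $P_n$ and $Q_n^+$ shrinking to $y$. They preserve $\mu$. Let $\psi_n:\disk\to P_n$ and $\phi_n:\disk\to Q_n^+$ be Riemann maps that send $0$ to $y$. Then $\beta_n:=\phi_n^{-1}\circ\Phi_n\circ\psi_n$ is a Blaschke product of degree between $2$ and $D_0^2$. The point $\beta_n(0)$ and the critical values lie in a disk $\{|z|<\rho\}$, with $\rho<1$ independent of $n$. The preimage of this disk is connected, contains $0$ and all zeros of $\beta_n$, and is surrounded by an annulus of definite modulus. So a subsequence of $(\beta_n)$ converges to a Blaschke product $\beta$ of degree at least $2$.

In a local coordinate at $y$, we may also assume that $(\phi_n-y)/|\phi_n'(0)|$ and $(\psi_n-y)/|\psi_n'(0)|$ converge to univalent maps $\phi$ and $\psi$. Under both rescalings, $\mu$ converges in measure to the constant $\mu(y)$. Hence $\phi\circ\beta$ and $\psi$ pull this constant line field back to the same line field. This means that the holomorphic function $(\phi\circ\beta)'/\psi'$ is real, so it is a non-zero constant. But $\beta$ has a critical point in $\disk$. This contradiction proves (2).

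Finally, structurally stable maps are dense in $\Rat_d$, and a structurally stable map that is not hyperbolic has an invariant line field on its Julia set \cite{MSS,McS}. Such a map is not a Latt\`es map. If it lies in $\mathcal P$, then by (2) the line field is non-trivial on some $\partial Y_i$. Straightening transports it to a connected polynomial Julia set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Rigidity}]
We apply Section \ref{Sec_Geometry} with $g=f$. Here $R=\emptyset$, because by (P3) a periodic critical fiber would be an $r$-stable continuum meeting $J(f)$. So the statement on line fields follows from Theorem \ref{Thm_Reduction}. It remains to prove that $h$ is quasiconformal: if $h$ is also conformal on the Fatou set, its Beltrami coefficient then vanishes or defines an invariant line field on $J(f)$. We use the method of Heinonen and Koskela \cite{HK}, which was applied to rigidity in \cite{PR,KSS}.

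Let $A\subset K$ be the set of points that have unbounded degree or a dense orbit in $\Cc$. We claim that there is $H$ such that every point of $A$ lies in arbitrarily small $H$-good pieces. For unbounded degree, this is Proposition \ref{Prop_Unbounded}. If there are dense orbits, fix one, say that of $z$. By the same proposition, $z$ lies in infinitely many pieces of degree at most some $D$. Every dense orbit enters all these pieces, so the claim follows from Lemma \ref{Lem_Entry} and Lemma \ref{Lem_Bounded} with the bound $D_0D$.

The points of $E:=J(f)\setminus A$ are conical and their orbits are not dense. The same holds for the points of $h(E)$ under $h\circ f\circ h^{-1}$. The Julia points whose orbits avoid a given open disk form a closed, forward invariant set that is nowhere dense in $\Cc$. By Lemma \ref{Lem_Koebe}, no conical point is a density point of this set. Using countably many disks, we see that $h(E)$ has zero area.

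For every $x\in E$ there is an integer $m$ such that
\begin{equation}
\label{Eqn_Doubling}
\bigl(\diam h(B(x,5s))\bigr)^2\leq m\,\area h(B(x,s))
\end{equation}
for arbitrarily small $s$. To see this, let $W_n(t)$ be the component of $f^{-n}(B(f^n(x),t))$ containing $x$. Choose a small $t_0$ and a sequence of $n$ along which $f^n$ has bounded degree on $W_n(2t_0)$. Lemma \ref{Lem_Koebe} gives $t_1>0$ and $s_n\to0$ with $W_n(t_1)\subset B(x,s_n)$ and $B(x,5s_n)\subset W_n(t_0)$. Applied to the conjugate map, it shows that $h(W_n(t_1))$ contains a disk of radius comparable to $\diam h(W_n(t_0))$. This proves \eqref{Eqn_Doubling}. Let $E_m$ be the set of $x\in E$ for which it holds with the constant $m$.

Fix a small disk $O$, use Euclidean coordinates on $O$ and $h(O)$, and let $\sigma>0$. Let $\mathcal S_0$ consist of the maximal ones among the $H$-good pieces in $O$ of diameter less than $\sigma$. They are disjoint and cover $A\cap O$. For $m\geq1$, choose an open set of area less than $\sigma4^{-m}/m$ that contains $h(E)$. By Vitali's covering lemma, there are disjoint disks $B(x,s)$ that satisfy \eqref{Eqn_Doubling} and are mapped by $h$ into this open set, such that the disks $B(x,5s)$ cover $E_m\cap O$, lie in $O$, and have diameter less than $\sigma$. Let $\mathcal S_m$ be the family of these larger disks.

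Write $S^*$ for the $(\diam S)$-neighborhood of $S$, and put
\[
\rho_m:=\sum_{S\in\mathcal S_m}\frac{\diam h(S)}{\diam S}\,\chi_{S^*}\;,\qquad
\rho:=\|Dh\|\,\chi_{O\setminus J(f)}+\sum_{m\geq0}\rho_m\;.
\]
The members of each $\mathcal S_m$ contain disjoint disks of comparable size. So the maximal function inequality gives
\[
\|\rho_m\|_2^2\leq C\sum_{S\in\mathcal S_m}(\diam h(S))^2\;,
\]
where $C$ depends only on $H$. The last sum is at most $H^2\area h(O)$ for $m=0$, and at most $\sigma4^{-m}$ for $m\geq1$. Since $h$ is quasiconformal on the Fatou set, we get $\|\rho\|_2^2\leq C'(\area h(O)+\sigma)$, with $C'$ independent of $O$ and $\sigma$.

Let $[a,b]\subset O$ be a horizontal or vertical segment of length greater than $\sigma$. Its image is connected, and is covered by $h([a,b]\setminus J(f))$ and by the sets $h(S)$ for which $S$ meets $[a,b]$. Hence
\[
|h(a)-h(b)|\leq\int_{[a,b]}\rho
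\]
for all such segments on almost every line. Let $\sigma\to0$ and take a weak limit of the functions $\rho$. It follows that $h\in W^{1,2}(O)$ and $\int_O\|Dh\|^2\leq 2C'\area h(O)$. In particular, $h$ is differentiable almost everywhere. Shrinking $O$ to a point, we find that $\|Dh\|^2$ is bounded almost everywhere by $2C'$ times the Jacobian. So $h$ is quasiconformal.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Approximation by Hyperbolic Maps}
\label{Sec_Approximation}

Maps near $f$ may be infinitely renormalizable, and we do not know that they are rigid. As in \cite{KvS}, it is enough to know that they cannot be deformed very far. For a map $h:\Cc\to\Cc$, write $\|h\|:=\sup_z\dist(h(z),z)$. A {\em deformation} of a rational map $g$ is an orientation-preserving homeomorphism $h$ that fixes $0$, $1$ and $\infty$, is conformal on the attracting basins of $g$, and conjugates $g$ to a rational map.

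\begin{lemma}[No Deformations of Intermediate Size]
\label{Lem_Deformation}
Let $f$ be cw-expansive and not a flexible Latt\`es map. For every sufficiently small $\tau>0$, there is a neighborhood of $f$ in which no map has a deformation $h$ with $\|h\|=\tau$.
\end{lemma}
\begin{proof}
Suppose that $g_n\to f$ have deformations $h_n$ with $\|h_n\|=\tau$. We pass to subsequences freely. The maps $h_n\circ g_n\circ h_n^{-1}$ are uniformly close to $f$. For small $\tau$, they therefore converge to a map $\tilde f\in\mathcal N$.

On the Fatou set of $f$, the $h_n$ converge locally uniformly to a holomorphic map $h$ with $h\circ f=\tilde f\circ h$. For small $\tau$, it is non-constant near the attracting cycles. By Lemma \ref{Lem_Fatou}, it is non-constant on every component, and so it is injective.

The inverses $\pi_n:=h_n^{-1}$ are equicontinuous. Otherwise there would be closed disks that shrink to a point $y$ and whose images under $\pi_n$ converge to a continuum $L$. Each $f^j(L)$ lies within distance $\tau$ of $\tilde f^j(y)$. So $L$ is $2\tau$-stable and must lie in the Fatou set. But then $h$ is constant on $L$, which is impossible.

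Thus $\pi_n$ converges uniformly to a map $\pi$ with $\pi\circ\tilde f=f\circ\pi$ and $\|\pi\|=\tau$. It fixes $0$, $1$ and $\infty$. It sends critical points of $\tilde f$ to critical points of $f$, because each $\pi_n$ preserves critical points. As a uniform limit of homeomorphisms, it has connected point preimages \cite{Whyburn}. A point $z$ of the Fatou set has the single preimage $h(z)$. For small $\tau$, the orbit of $h(z)$ enters $T$, while orbits in $\pi^{-1}(J(f))$ stay near $J(f)$ and avoid $T$. Hence $\pi^{-1}(J(f))=X_{\tilde f}$.

Suppose that $\tilde f$ has a periodic fiber $Y$ containing a critical point. By (P3), all forward images of $\pi(Y)\subset J(f)$ have diameter at most $r/2+2\tau\leq r$. So $\pi(Y)$ is a single point. It is a periodic critical point of $f$ in $J(f)$, which is absurd.

Therefore $R=\emptyset$ for $\tilde f$. The preimages under $\pi$ of points of $J(f)$ are connected subsets of $X_{\tilde f}$ whose forward images have diameter at most $2\tau\leq\eta$. By \eqref{Eqn_Summary}, they are points. So $\pi^{-1}$ is a topological conjugacy from $f$ to $\tilde f$ that is conformal on the Fatou set. By Theorem \ref{Thm_Rigidity}, it is a M\"obius transformation, hence the identity. This contradicts $\|\pi\|=\tau$.
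\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Approximation}]
Every flexible Latt\`es map is a limit of postcritically finite maps that are not Latt\`es maps \cite{BG}. So we may assume that $f$ is not a flexible Latt\`es map. Suppose that $f$ is not a limit of hyperbolic maps.

Let $a(g)$ be the number of critical points of $g$, with multiplicity, that converge to attracting cycles. Put $a:=\limsup_{g\to f}a(g)$, so that $a<2d-2$. We work in a neighborhood of $f$ on which $a(g)\leq a$. There, the set $\mathcal O:=\{g:a(g)=a\}$ is open and accumulates at $f$. On $\mathcal O$ the number of attracting cycles is locally constant, since a new cycle would attract another critical point. Hence the maps in $\mathcal O$ are $J$-stable, and their Fatou sets consist of attracting basins \cite{MSS,Mane}.

The M\"obius group acts properly on $\Rat_d$ by conjugation. Let $\Sigma$ be a small open ball of complex dimension $2d-2$, centered at $f$ and transverse to the conjugacy class of $f$, whose closure meets this class only in $f$. Then no map close to $f$ is M\"obius conjugate to a map in $\Sigma$ outside the concentric ball $\frac12\Sigma$. So we can fix $\tau$ as in Lemma \ref{Lem_Deformation} so small that for $g$ near $f$, no deformation with $\|h\|\leq\tau$ leads to a conjugate of a map in $\Sigma\setminus\frac12\Sigma$.

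Choose $g\in\mathcal O\cap\Sigma$ very close to $f$, such that its critical points are simple and have infinite, pairwise disjoint orbits. On each attracting cycle, mark one point $z$, and let $\kappa$ be the Koenigs function of the return map at $z$, normalized by $\kappa'(z)=1$. Mark the critical points attracted to this cycle, say $l$ of them, and choose iterates $v_1,\dots,v_l$ of them in the domain of $\kappa$. Record the multiplier and the ratios $[\kappa(v_1):\dots:\kappa(v_l)]$. Over all cycles, this gives $a$ complex numbers.

Maps in $\Sigma$ with such marked periodic and critical points form a finite branched cover of $\Sigma$. In it, consider the marked maps for which the corresponding points $v_i$ are attracted to the corresponding periodic points and the recorded numbers are the same as for $g$. Let $Z$ be the connected component of this set that contains $g$. It is locally an analytic set of dimension at least $2d-2-a\geq1$. The marked critical points remain distinct on $Z$, because no ratio $\kappa(v_i)/\kappa(v_j)$ with $i\neq j$ is a power of the multiplier. So all maps in $Z$ lie in $\mathcal O$.

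Over a holomorphic disk in $Z$, matching the functions $\kappa/\kappa(v_1)$ gives conformal conjugacies near the attracting cycles. They respect all critical orbits in the basins, so they lift to the entire basins. By the $\lambda$-lemma \cite{MSS}, they extend to a holomorphic motion of $\Cc$ by conjugacies. If $a=0$, such a motion is given by $J$-stability. Any two points of $Z$ are joined by a chain of holomorphic disks. Hence, up to M\"obius conjugacy, every map in $Z$ is reached by a continuous path of deformations of $g$ that starts at the identity. By Lemma \ref{Lem_Deformation}, $\|h\|<\tau$ along this path. So $Z$ lies over $\frac12\Sigma$.

We claim that $Z$ is compact. Let marked maps $g_n\in Z$ converge to a marked map $g_\infty$. Its marked cycles have the recorded multipliers. The conformal conjugacies from $g$ to $g_n$ form a normal family on each basin, and a limit of them semiconjugates $g$ to $g_\infty$. So the points $v_i$ of $g_\infty$ are attracted to the correct periodic points, and their Koenigs coordinates are the limits of those for $g_n$.

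For a given cycle, these limits cannot all vanish. If they did, the marked critical points would land on the cycle. The cycle would then attract a further critical point with infinite orbit, and $a(g_n)>a$ for large $n$. Hence $g_\infty$ has the recorded ratios and belongs to $Z$.

Thus $Z$ is a compact connected analytic set of positive dimension with a finite-to-one holomorphic map into the ball $\Sigma$. This contradicts the maximum principle.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
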